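\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\PP}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\U}{\mathbb U}
\newcommand{\1}{\mathbf 1}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\cP}{\mathcal P}
\newcommand{\cF}{\mathcal F}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}

\title{\bf The largest sums of random multiplicative functions\\ over short intervals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the almost sure size of the largest sum of a random multiplicative function over an interval of length $H$ starting in $[X,2X]$. It is asymptotic to $\sqrt{\kappa H\log(X/H)}$, with $\kappa=1$ in the Steinhaus model and $\kappa=12/\pi^2$ in the Rademacher model, whenever $H\ge\exp((\log\log X)^{10})$ and $X/H$ exceeds every fixed power of $\log X$. The Cs\"org\H{o}--R\'ev\'esz law for increments of random walks thus survives the multiplicative dependence. We treat the sum as a stochastic volatility series indexed by the primes, split it into a martingale and a long-range dependent part, and combine Freedman's inequality with chaining.
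\end{abstract}

\section{Introduction and motivation}

How much cancellation the M\"obius function shows in \emph{every} short interval is far from understood, even under the Riemann hypothesis. Since Wintner \cite{Wi}, questions of this kind have been studied for random multiplicative functions, which keep the multiplicative structure and replace the values at primes by independent random variables.

\begin{definition}\label{def}
Let $f(p)$, $p$ prime, be independent. In the \emph{Steinhaus model}, $f(p)$ is uniform on the unit circle and $f$ is completely multiplicative. In the \emph{Rademacher model}, $f(p)$ is uniform on $\{-1,1\}$, and $f$ is multiplicative and vanishes off the squarefree integers.
\end{definition}

\subsection{The increment problem}

We are interested in the largest values of
\[
S(x,H):=\sum_{x<n\le x+H}f(n).
\]
For independent random signs the answer is classical. By the theorems of Erd\H{o}s and R\'enyi \cite{ER} and of Cs\"org\H{o} and R\'ev\'esz \cite{CR}, the largest increment of length $H$ up to time $X$ is almost surely asymptotic to $\sqrt{2H\log(X/H)}$, provided that $H/\log X\to\infty$ and $\log(X/H)/\log\log X\to\infty$.

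For random multiplicative functions, long sums do not behave like random walks. Harper \cite{Ha23} showed that $\sum_{n\le x}f(n)$ almost surely has fluctuations of size $\sqrt x(\log\log x)^{1/4-o(1)}$. The matching upper bound is due to Durkan and Pearce-Crump \cite{DP} and to Verreault \cite{Ve}.

For a single short interval, central limit theorems were obtained by Chatterjee and Soundararajan \cite{CS} and by Soundararajan and Xu \cite{SX}. Pandey, Wang and Xu \cite{PWX} studied moments of fixed order and the distribution over moving intervals. The work closest to ours is that of Shala \cite{Sh}, who extends the framework of \cite{SX} to large fluctuations. For suitable lengths $H=H(x)$, this gives the almost sure lower bound
\[
\limsup_{x\to\infty}\frac{|S(x,H)|}{\sqrt{H\log(x/H)}}>0 .
\]
To our knowledge, neither an upper bound of this order nor the value of the constant has been obtained for any $H=x^\theta$, $0<\theta<1$.

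The difficulty is that there are about $X/H$ essentially different intervals. One therefore needs Gaussian tail bounds down to probability $H/X$, which corresponds to moments of order $\log(X/H)$. Hypercontractivity alone gives only $|S(x,H)|\le\sqrt H\,x^{o(1)}$. In this article we prove the upper bound, identify the constant, and show that the maximum over $[X,2X]$ has an almost sure limit. The result is uniform in $H$ and includes intervals much shorter than any power of $X$.

\subsection{A stochastic volatility point of view}

Our method comes from the work of Betken, Giraudo and Kulik \cite{BGK} on the tail empirical process of long memory stochastic volatility series. They separate a martingale from a predictable, long-range dependent part, and they control the martingale uniformly by chaining. Each link of the chain is bounded by Freedman's inequality on the event that its conditional variance stays below a threshold. The probability of exceeding that threshold is estimated separately.

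A multiplicative sum has the same structure if the primes play the role of time. Grouping the integers by their largest prime factor gives, in the Rademacher model, $S=\sum_pf(p)A_p$. Here $f(p)$ is fresh noise, while the ``volatility'' $A_p$ depends on all earlier primes. This martingale is a standard tool in the subject; see Harper \cite{Ha13} and Lau, Tenenbaum and Wu \cite{LTW}. Hardy \cite{Har} used uniform bounds for its conditional variance to study maxima of exponential sums, a problem posed in \cite{BNR}.

The limit theorems for Gaussian sequences used in \cite{BGK} have no counterpart here, and two arithmetic arguments take their place. If $H$ exceeds a small power of $X$, we show that the volatility is almost constant with very high probability. We then remove the long-range dependent part by applying Freedman's inequality repeatedly along the largest prime factors. For smaller $H$, we count multiplicative relations in an interval by a packing argument, which reaches moments of order $\log X$.

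\subsection{Organisation of the paper}

Section \ref{sec:main} contains the main theorem and its corollaries. The proofs are in Section \ref{sec:proofs}. After introducing the decomposition, we treat the long-range dependent part, then the upper bound for the martingale part and the chaining, and finally the lower bound. Three auxiliary inequalities are collected in the Appendix.

\section{Main results}\label{sec:main}

\subsection{Assumptions}

\begin{assumption}\label{ass}
The function $f$ follows one of the two models of Definition \ref{def}. Its support $\cN$, the density $\varrho$ of $\cN$, the set $\U$ and the constants $\nu$ and $\kappa=2\nu\varrho$ are as follows.
\begin{center}
\begin{tabular}{l|ccccc}
 & $\cN$ & $\varrho$ & $\U$ & $\nu$ & $\kappa$\\ \hline
Steinhaus & $\mathbb N$ & $1$ & $\{|u|=1\}$ & $1/2$ & $1$\\
Rademacher & squarefree integers & $6/\pi^2$ & $\{-1,1\}$ & $1$ & $12/\pi^2$
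\end{tabular}
\end{center}
\end{assumption}

\subsection{The largest increments}

\begin{theorem}\label{thm}
Let Assumption \ref{ass} hold, and let $\eps\in(0,1)$ and $u\in\U$. There is a constant $A=A(\eps)$ such that, almost surely, for all sufficiently large $X$ and all $H$ with
\begin{equation}\label{range}
\exp\big((\log\log X)^{10}\big)\le H\le X/(\log X)^A,
\end{equation}
we have
\begin{align}
\sup_{X\le x\le2X}\ \sup_{0\le H'\le H}|S(x,H')|&\le(1+\eps)\sqrt{\kappa H\log(X/H)},\label{upper}\\
\sup_{X\le x\le(1+\eps)X}\Re\big(uS(x,H)\big)&\ge(1-\eps)\sqrt{\kappa H\log(X/H)}.\label{lower}
\end{align}
\end{theorem}

Taking $\eps=1/2$ shows that $\sqrt{H\log(X/H)}$ is the correct order of magnitude throughout \eqref{range}, with an absolute constant $A$.

\subsection{Limit laws}

\begin{corollary}\label{cor1}
Let $H=H(X)\ge\exp((\log\log X)^{10})$ satisfy $\log(X/H)/\log\log X\to\infty$. Then, almost surely,
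\[
\lim_{X\to\infty}\ \sup_{X\le x\le2X}\frac{|S(x,H)|}{\sqrt{H\log(X/H)}}=\sqrt\kappa .
\]
\end{corollary}

\begin{corollary}\label{cor2}
Let $H(x)\ge\exp((\log\log x)^{11})$ be non-decreasing, with $H(x)/x$ non-increasing and $\log(x/H(x))/\log\log x\to\infty$. Then, for each $u\in\U$, almost surely,
\[
\limsup_{x\to\infty}\frac{\Re(uS(x,H(x)))}{\sqrt{H(x)\log(x/H(x))}}
=\limsup_{x\to\infty}\frac{|S(x,H(x))|}{\sqrt{H(x)\log(x/H(x))}}=\sqrt\kappa .
\]
In particular, $\limsup_{x\to\infty}|S(x,x^\theta)|/\sqrt{x^\theta\log x}=\sqrt{\kappa(1-\theta)}$ for $0<\theta<1$.
\end{corollary}

\begin{remark}\rm
Restrictions are needed at both ends of \eqref{range}. For $H=o(\log X)$, the bound \eqref{lower} contradicts $|S(x,H)|\le H+1$. For $H=X/2$, the bound \eqref{upper} would imply $\sum_{n\le x}f(n)=O(\sqrt x)$, which contradicts \cite{Ha23}. We do not settle the remaining ranges $\log X\ll H<\exp((\log\log X)^{10})$ and $X/(\log X)^A<H=o(X)$.
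\end{remark}

\section{Proofs}\label{sec:proofs}

\subsection{Proof of Theorem \ref{thm}}

Fix $\eps\in(0,1/100)$. It suffices to prove the theorem with factors $1\pm O(\eps)$ on the right-hand sides. We assume that $X$ is large in terms of $\eps$. The constants in $O(\cdot)$, and those called $C$, are absolute.

We write $P(n)$ for the largest prime factor of $n$, $\omega(n)$ for its number of distinct prime factors, and $\tau(n)$ for its number of divisors. The $z$-smooth and $z$-rough parts of $n$ are its largest divisors composed of primes $\le z$ and of primes $>z$, respectively. Put
\[
L=\log X,\quad \ell=\log L,\quad h=\log H,\quad D=X/H,\quad \Phi(H)=\sqrt{\kappa H\log(X/H)} .
\]

The parameters are chosen in the following order.
\begin{enumerate}
\item Choose $\delta\in(0,1)$ so small that at most $\eps^4X$ integers $n\le4X$ satisfy $P(n)\le X^\delta$. This is possible by Dickman's theorem.
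\item Put $m_0=\lceil2/\delta\rceil$ and $\eta=\min\{10^{-6},\eps^2,\eps/(3m_0)\}$. Note that $\eta<\delta$.
\item Take $B=B(\eta)$ from Lemma \ref{lem:div}, and put $c=1/(4B)$ and $y=\exp(L^{1-c})$.
\item Let $A\ge10/\eps^2$ be large enough for the proof of Lemma \ref{lem:quad}.
\end{enumerate}

A \emph{window} is a set $I\subset[X,4X]$ of $H$ consecutive integers, where
\begin{equation}\label{adm}
\exp(\ell^9)\le H\le X/L^A .
\end{equation}
It is \emph{narrow} if $H\le X^\eta$ and \emph{wide} otherwise. We write $S(I)=\sum_{n\in I}f(n)$. Two distinct elements of a window have greatest common divisor less than $H$. Sieving by the squares of a large fixed set of primes shows that, uniformly over all windows,
\begin{equation}\label{sieve}
|I\cap\cN|\le(\varrho+o(1))H .
\end{equation}

\subsubsection{Decomposition of the sum}

Let $\cF_t=\sigma(f(p):p\le t)$. For a threshold $Y$ we write
\[
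S(I)=R_Y(I)+M_Y(I),\qquad R_Y(I):=\E[S(I)\mid\cF_Y]=\sum_{n\in I,\,P(n)\le Y}f(n).
\]
We call $R_Y$ the \emph{long-range dependent part} and $M_Y$ the \emph{martingale part}. Indeed,
\[
M_Y(I)=\sum_{p>Y}\xi_p(I),\qquad \xi_p(I)=\sum_{e\ge1}f(p^e)A_{p^e}(I),
\]
where $A_{p^e}(I)$ is the sum of $f(n/p^e)$ over the $n\in I\cap\cN$ with $P(n)=p$ and $p^e\,\|\,n$. The variables $A_{p^e}(I)$ are $\cF_{p-1}$-measurable. Hence the $\xi_p(I)$ are martingale differences, with predictable bounds
\[
|\xi_p(I)|\le\beta_p(I):=\sum_e|A_{p^e}(I)|.
\]
Only exponents $e\le2L$ occur. For $u\in\U$, orthogonality gives
\begin{equation}\label{bracket}
\langle I,I'\rangle_Y:=\sum_{p>Y}\E\big[\Re(u\xi_p(I))\Re(u\xi_p(I'))\mid\cF_{p-1}\big]
=\nu\Re\sum_{(n,n')}f(n)\overline{f(n')} .
\end{equation}
The last sum runs over $n\in I\cap\cN$ and $n'\in I'\cap\cN$ such that $P(n)=P(n')>Y$ and this prime divides both to the same power.

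For $I=I'$, the diagonal terms contribute $\nu N_Y(I)$, where
\[
N_Y(I):=\#\{n\in I\cap\cN:P(n)>Y\}.
\]
A prime larger than $H$ divides at most one element of $I$. Therefore,
\begin{equation}\label{private}
\langle I,I\rangle_Y=\nu N_Y(I)\quad\text{and}\quad\max_{p>Y}\beta_p(I)\le1\qquad\text{if }Y\ge H .
\end{equation}

\subsubsection{The long-range dependent part: narrow windows}

\begin{proposition}\label{prop:narrow}
Let $I$ be a narrow window and $\cS\subset I\cap\cN$. Then
\[
\PP\Big(\Big|\sum_{n\in\cS}f(n)\Big|>C\big(\sqrt{L|\cS|}+\sqrt H\big)\Big)\le2X^{-10}.
\]
\end{proposition}

The proof rests on two lemmas. The first shows that, in a multiplicative relation, a small random selection of the factors leaves few choices for most of the others. Its first step is a weighted form of the packing bound for constant weight codes.

\begin{lemma}\label{lem:moment}
Let $I$ be a window, $k\ge1$ an integer, $z\ge2$ and $\gamma\in(0,1)$, and assume $h\le\gamma^2L/8$. Suppose that every element of $\cS\subset I\cap\cN$ has $z$-rough part at least $\sqrt X$. Then
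\[
\Big\|\sum_{n\in\cS}f(n)\Big\|_{2k}\le C\Big(\sqrt{k(|\cS|+k)}+H^{2\gamma}K\Big),
\qquad K:=(20k/\gamma)^{h/\log z+1}.
\]
\end{lemma}

\begin{proof}
\emph{Step 1.} Let $Q\le(4X)^{2k}$ be a positive integer. Say that $n\in I$ is \emph{tied} to $Q$ if the $z$-rough part of $\gcd(n,Q)$ is at least $e^{\gamma L/4}$. We claim that at most $K$ elements of $I$ are tied to $Q$.

We may assume that there is at least one. Regard the prime factors $p>z$ of $Q$, listed with multiplicity, as distinct tokens of weight $\log p$. For each tied $n$, fix a set $T(n)$ of tokens whose product is the $z$-rough part of $\gcd(n,Q)$. Draw tokens without replacement, with probabilities proportional to their weights, until their product is at least $H$. This takes at most $h/\log z+1$ draws.

Before each draw, the weight already removed is less than $h$. Hence the conditional probability of drawing from $T(n)$ is at least
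\[
\frac{\gamma L/4-h}{2k\log(4X)}\ge\frac{\gamma}{20k}.
\]
So all draws lie in $T(n)$ with probability at least $1/K$. These events are disjoint for distinct $n$, because an integer that is at least $H$ divides at most one element of $I$. The claim follows.

\emph{Step 2.} In both models, the $2k$-th moment is at most the number of tuples $(n_1,\dots,n_{2k})\in\cS^{2k}$ in which each $n_i$ divides $\prod_{j\ne i}n_j$. Fix such a tuple. Call a position \emph{single} if its value occurs only once, and \emph{repeated} otherwise. Let $s$ be the number of single positions.

For a single position $i$, write the $z$-rough part of $n_i$ as $\prod_{j\neq i}g_{ij}$ with $g_{ij}\mid n_j$. Then $g_{ij}\le\gcd(n_i,n_j)<H$. Mark each of the $2k$ positions independently with probability $\gamma$, and let $Z_i$ be the sum of $\log g_{ij}$ over the marked $j\ne i$. Then $\E Z_i\ge\gamma L/2$ and $\operatorname{Var}Z_i\le h\,\E Z_i$. By Chebyshev's inequality,
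\[
\PP(Z_i<\gamma L/4)\le\frac{8h}{\gamma L}\le\gamma .
\]
Call a single position $i$ \emph{free} if it is marked or if $Z_i<\gamma L/4$. The expected number of free positions is at most $2\gamma s$, so some marking leaves at most $2\gamma s$ of them. For this marking, let $Q$ be the product of the entries at the repeated and the free positions. Every marked position contributes to $Q$. Therefore the entry at each single position that is not free is tied to $Q$.

\emph{Step 3.} There are at most $3^{2k}$ ways to divide the positions into repeated, free and remaining ones. Put $m=2k-s$ and $N=|\cS|+k$. The repeated positions carry at most $m/2\le k$ distinct values, so the number of ways to fill them is at most
\[
\sum_{r\le m/2}\binom Nr r^m\le\sum_{r\le m/2}e^rN^rk^{m-r}\le\big(6\sqrt{Nk}\big)^m .
\]
The free positions can be filled in at most $H^{2\gamma s}$ ways. By Step 1, the remaining ones can then be filled in at most $K^s$ ways. The number of tuples is thus at most $3^{2k}\max\{6\sqrt{Nk},H^{2\gamma}K\}^{2k}$.
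\end{proof}

\begin{lemma}\label{lem:count}
Let $I$ be a narrow window and $L\le z\le L^3$. The number $E(z)$ of $n\in I$ whose $z$-smooth part is at least $\sqrt X$ satisfies
\[
E(z)\le2H(24\ell^2/L)^{\lfloor h/\log z\rfloor}+\sqrt H .
\]
\end{lemma}

\begin{proof}
Let $n^*$ be the product of the prime powers $p^e\,\|\,n$ with $p\le z$ and $e\ge2$.

Suppose first that $n^*>H$. By removing factors $p$ or $p^2$ one at a time, we find a $z$-smooth squarefull divisor $d$ of $n$ with $H<d\le Hz^2$. Each such $d$ divides at most one element of $I$. With $\sigma=1/2-1/\log z$, the number of such $d$ is at most
\[
(Hz^2)^\sigma\prod_{p\le z}\Big(1+\frac{p^{-2\sigma}}{1-p^{-\sigma}}\Big)
\le z\sqrt H\,e^{-h/\log z}(\log z)^{O(1)}\le\sqrt H .
\]
Here we used $p^{-2\sigma}\le e^2/p$ and $h\ge\ell^9$.

Now suppose that $n$ is counted by $E(z)$ and $n^*\le H$. Then $n$ has at least $(L/2-h)/\log z\ge L/(12\ell)$ distinct prime factors $p\le z$. Put $j=\lfloor h/\log z\rfloor\le L/(24\ell)$. Then $n$ has at least $(L/(24\ell))^j/j!$ divisors $d$ that are products of $j$ distinct primes $p\le z$. Any such product satisfies $d\le H$, so it divides at most $2H/d$ elements of $I$. Moreover,
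\[
\sum_d\frac1d\le\frac1{j!}\Big(\sum_{p\le z}\frac1p\Big)^j\le\frac{\ell^j}{j!}.
\]
Counting the pairs $(n,d)$ in two ways gives the first term of the bound.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:narrow}]
Put $z_1=L^2h^{-1/2}$ and $z_2=L^2h^{1/2}$. Since $\sqrt H=(\sqrt{z_1})^{h/\log z_1}$ and $h\ge\ell^9$, Lemma \ref{lem:count} gives
\[
E(z_1)\le2L\sqrt H\,(24\ell^2h^{-1/4})^{h/\log z_1}+\sqrt H\le2\sqrt H .
\]
It also gives $E(z_2)\le2LH^{0.64}+\sqrt H\le H^{3/4}$, because $z_2\le L^{5/2}$.

We split $\cS$ into three sets. Let $\cS_0$ consist of the elements counted by $E(z_1)$, let $\cS_1$ consist of the other elements counted by $E(z_2)$, and let $\cS_2$ be the rest. The sum over $\cS_0$ is at most $2\sqrt H$ in absolute value. For $i=1,2$, the elements of $\cS_i$ have $z_i$-rough part at least $\sqrt X$. We apply Lemma \ref{lem:moment} to $\cS_i$ with $z=z_i$ and $k=k_i$, where
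\[
k_1=\lceil Lh^{-1/2}\rceil,\qquad k_2=\lceil L\rceil,\qquad\gamma=\frac{\log h}{100\ell}.
\]
The condition $h\le\gamma^2L/8$ holds. Indeed, if $h\ge\sqrt L$, then $\gamma\ge1/200$ and $h\le10^{-6}L$. If $h<\sqrt L$, it follows from $\gamma\ge1/(100\ell)$.

Since $40/\gamma\le h^{1/8}$, we have $20k_i/\gamma\le\sqrt{z_i}\,h^{-1/8}$ for $i=1,2$. As $\log z_i\le3\ell$, in both cases
\[
H^{2\gamma}K\le L^2\sqrt H\exp\Big(\frac{h\log h}{50\ell}-\frac{h\log h}{24\ell}\Big)\le\sqrt H\,e^{-h/\ell}.
\]
Since $|\cS_1|\le H^{3/4}$, the sum over $\cS_1$ has $L^{2k_1}$-norm at most $C\sqrt He^{-h/\ell}$. By Markov's inequality, its modulus exceeds $\sqrt H$ with probability at most $\exp(-k_1h/\ell)\le X^{-10}$. The sum over $\cS_2$ has $L^{2k_2}$-norm at most $C(\sqrt{L|\cS|}+\sqrt H)$. Its modulus exceeds $e^5$ times this bound with probability at most $X^{-10}$.
\end{proof}

\subsubsection{The long-range dependent part: wide windows}

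Put $\Lambda=\min\{D^\eps,y\}$. The following lemma controls the conditional variances and covariances that occur for wide windows.

\begin{lemma}\label{lem:quad}
Let $I,I'$ be wide windows of the same length $H$. Let $\cS\subset I\cap\cN$ and $\cS'\subset I'\cap\cN$ have at most $\vartheta H$ elements each. Let $\cP\subset\cS\times\cS'$ be a set of pairs satisfying
\begin{equation}\label{pairs}
\gcd(n,n')\ge y\qquad\text{and}\qquad\max\{n,n'\}/\gcd(n,n')\ge\Lambda .
\end{equation}
Then $Q=\sum_{(n,n')\in\cP}f(n)\overline{f(n')}$ satisfies
\[
\PP\big(|Q|>\vartheta^{1/4}HL^{-20}\big)\le D^{-100}.
\]
\end{lemma}

The second condition in \eqref{pairs} holds automatically when $n\ne n'$ lie in the same window, since then $\gcd(n,n')<H$.

\begin{proof}
Write $n=dr$ and $n'=ds$ with $d=\gcd(n,n')$. Then $Q=\sum_{r,s}w(r,s)f(r)\overline{f(s)}$, where $r,s\in\cN$ are coprime and
\[
w(r,s)=\#\{d:(dr,ds)\in\cP\}\le H/\max\{r,s\}+1 .
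\]
For pairs in $\cP$ we have $\max\{r,s\}\ge\rho_d:=\max\{\Lambda,X/d\}$. Lemma \ref{lem:hyper}, with $b=\lceil\log_2k\rceil+7$, therefore gives
\[
\|Q\|_{2k}^2\le\sum_{r,s}(\tau(r)\tau(s))^bw(r,s)^2
\le\sum_{(n,n')\in\cP}\big(\tau(n)^{2b}+\tau(n')^{2b}\big)\Big(\frac H{\rho_d}+1\Big).
\]
Given $n$ and a divisor $d\ge y$ of $n$, there are at most $H/d+1$ choices of $n'$. The same holds with the roles of $n$ and $n'$ exchanged. Furthermore,
\[
\Big(\frac Hd+1\Big)\Big(\frac H{\rho_d}+1\Big)\le\frac{H^2}X+\frac Hy+\frac H\Lambda+1\le\frac{4H}\Lambda .
\]
By the Cauchy--Schwarz inequality and Lemma \ref{lem:div},
\[
\|Q\|_{2k}^2\le\frac{4H}\Lambda\Big(\sum_{n\in\cS}\tau(n)^{2b+1}+\sum_{n'\in\cS'}\tau(n')^{2b+1}\Big)
\le\frac{8\vartheta^{1/2}H^2L^{(2k)^B}}\Lambda .
\]
The probability in question is thus at most $(8L^{40+(2k)^B}/\Lambda)^k$.

If $\Lambda=D^\eps$, take $k=\lceil200/\eps\rceil$. We choose $A$ so large that $8L^{40+(2k)^B}\le L^{\eps A/2}\le\Lambda^{1/2}$. The bound is then at most $D^{-100}$.

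If $\Lambda=y$, take $k=\lceil L^{2c}\rceil$. Then $(2k)^B\le4^B\sqrt L$, so that $L^{(2k)^B}=y^{o(1)}$. The bound is at most $y^{-k/2}\le\exp(-L^{1+c}/2)\le D^{-100}$.
\end{proof}

\begin{proposition}\label{prop:wide}
If $I$ is a wide window, then $\PP(|R_y(I)|>\sqrt H)\le D^{-98}$.
\end{proposition}

\begin{proof}
Consider the $n\in I\cap\cN$ with $P(n)\le y$. Write $n=p_1^{e_1}p_2^{e_2}\cdots$ with $p_1>p_2>\cdots$, and call the numbers $a_j(n)=p_1^{e_1}\cdots p_j^{e_j}$, $j\ge0$, the \emph{heads} of $n$. The heads form a tree with root $1$, in which $a_{j+1}(n)$ is a child of $a_j(n)$. For a head $a$, let $T_a$ be the sum of $f(n/a)$ over those $n$ that have head $a$. In particular, $T_1=R_y(I)$.

\emph{Step 1: one generation.} If $a<y$, then $a\notin I$, and so
\[
T_a=\sum_p\sum_ef(p^e)T_{ap^e},
\]
where $ap^e$ runs over the children of $a$. Since $T_{ap^e}$ is $\cF_{p-1}$-measurable, this is a sum of martingale differences indexed by $p$. Put $W_a=\sum_{p,e}|T_{ap^e}|^2\le H^2$. The real and imaginary parts of $T_a$ have conditional variance at most $W_a$. Their increments have the predictable bounds $\sum_e|T_{ap^e}|\le\sqrt{2LW_a}$.

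We apply Lemma \ref{lem:freedman} with variance threshold $v$, increment bound $\sqrt{2Lv}$ and level $L^2\sqrt v/2$, for every power of two $v\in[1,2H^2]$. Each application fails with probability at most $\exp(-L^{3/2}/6)$. Taking the least such $v\ge W_a$, we conclude that, outside an event of probability at most $X^{-100}$,
\[
|T_a|^2\le L^4(1+W_a)\qquad\text{for all heads }a<y .
\]

\emph{Step 2: iteration.} Call a head $a\ge y$ a \emph{leaf} if its parent is smaller than $y$. Each $n$ has exactly one leaf among its heads. Iterating Step 1 gives
\begin{equation}\label{iterate}
|R_y(I)|^2\le\sum_{a<y}L^{4\omega(a)+4}+\sum_{j\ge1}L^{4j}\sum_{\substack{a\text{ leaf}\\ \omega(a)=j}}|T_a|^2 .
\end{equation}
The first sum is at most $yL^{4\log_2y+4}=X^{o(1)}$.

Let $\cS_j$ be the set of $n$ whose leaf is $a_j(n)$. The inner sum in \eqref{iterate} equals $|\cS_j|+Q_j$, where $Q_j$ is the sum of $f(n)\overline{f(n')}$ over distinct $n,n'\in\cS_j$ with the same leaf. These pairs satisfy \eqref{pairs}.

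\emph{Step 3: the sets $\cS_j$ are small.} Let $n\in\cS_j$. Then $a_{j-1}(n)<y$, so $j\le2\log_2y$. Also $p_j\le y$, and $p_j<y^{1/(j-1)}$ if $j\ge2$. Hence all prime factors of $n/a_{j-1}(n)$ are at most $w:=y^{8/j}$, where $16\le w\le y^8$.

Since $n/a_{j-1}(n)>X/y>\sqrt H$, the integer $n$ has a $w$-smooth divisor $d$ with $\sqrt H<d\le w\sqrt H\le H$. Rankin's trick yields
\[
|\cS_j|\le\sum_{\substack{d>\sqrt H\\P(d)\le w}}\frac{2H}d
\le2H^{1-1/(2\log w)}\prod_{p\le w}\big(1-p^{-1+1/\log w}\big)^{-1}
\le HL^{O(1)}e^{-j\eta L^c/16}.
\]
In particular, $|\cS_j|\le HL^{-100j}$.

By Lemma \ref{lem:quad}, we have $|Q_j|\le HL^{-25j}$ for all $j$, outside an event of probability at most $2LD^{-100}$. The right-hand side of \eqref{iterate} is then at most $X^{o(1)}+2H\sum_{j\ge1}L^{-21j}\le H$.
\end{proof}

\subsubsection{The martingale part: upper tail}

\begin{lemma}\label{lem:char}
Let $I$ be a wide window. Outside an event of probability at most $2D^{-100}$,
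\[
\big|\langle I,I\rangle_y-\nu N_y(I)\big|\le HL^{-20}\qquad\text{and}\qquad\max_{p>y}\beta_p(I)\le\sqrt HL^{-18}.
\]
\end{lemma}

\begin{proof}
The first bound follows from \eqref{bracket} and Lemma \ref{lem:quad}.

For the second, let $p>y$. Then $|A_{p^e}(I)|$ is the modulus of a sum of $f(n)$ over at most $2H/y$ elements of $I\cap\cN$. Take $k=\lceil L^{2c}\rceil$. Lemmas \ref{lem:hyper} and \ref{lem:div}, together with the Cauchy--Schwarz inequality, give
\[
\|A_{p^e}(I)\|_{2k}^2\le(2/y)^{1/2}HL^{(2k)^B}\le Hy^{-1/3}.
\]
Hence $|A_{p^e}(I)|>\sqrt HL^{-20}$ has probability at most $y^{-k/4}\le X^{-200}$. A union bound over $p^e\le4X$ finishes the proof.
\end{proof}

\begin{proposition}\label{prop:tail}
For every window $I$, we have $\PP\big(|S(I)|>(1+C\eps)\Phi(H)\big)\le D^{-1-\eps}$.
\end{proposition}

\begin{proof}
Let $Y=H$ if $I$ is narrow, and $Y=y$ if $I$ is wide. We first show that
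\begin{equation}\label{Rsmall}
|R_Y(I)|=O(\eps)\Phi(H)\quad\text{outside an event of probability at most }2D^{-10}.
\end{equation}
For wide windows this follows from Proposition \ref{prop:wide}, since $\log D\to\infty$.

For narrow windows we use an argument of Erd\H{o}s \cite{Er}. For each $p\le H$, delete from $I$ one element $n_p$ that is divisible by the highest power of $p$. Any power of $p$ dividing another element $n$ divides $n-n_p$, and $\prod_{n\ne n_p}|n-n_p|$ divides $(H-1)!$. So the product of the remaining $H$-smooth elements divides $(H-1)!$. Consequently, $I$ contains at most $\pi(H)+Hh/L\le2\eps^2H$ integers that are $H$-smooth. As $\log D\ge L/2$, Proposition \ref{prop:narrow} gives \eqref{Rsmall}.

By \eqref{sieve}, and by \eqref{private} or Lemma \ref{lem:char}, we have
\[
\langle I,I\rangle_Y\le(1+\eps)\kappa H/2\qquad\text{and}\qquad\max_{p>Y}\beta_p(I)\le\sqrt HL^{-18}
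\]
outside an event of probability at most $2D^{-100}$. We apply Lemma \ref{lem:freedman} with these two thresholds and level $(1+2\eps)\Phi(H)$. Note that $\sqrt HL^{-18}\Phi(H)=o(H)$. For each $u\in\U$, the probability that the two bounds hold and $\Re(uM_Y(I))\ge(1+2\eps)\Phi(H)$ is therefore at most $D^{-1-2\eps}$.

Finally, $|M_Y(I)|\le(1+\eps)\max_u\Re(uM_Y(I))$, where $u$ ranges over a fixed set of $O(1/\eps)$ points of $\U$. A union bound completes the proof.
\end{proof}

\subsubsection{Chaining}

\begin{proposition}\label{prop:chain}
With probability at least $1-L^{-2}$, the following holds. For every real $H$ with $\exp(2\ell^9)\le H\le X/L^A$ and every set $J\subset[X,4X]$ of at most $H$ consecutive integers,
\[
|S(J)|\le(1+O(\eps))\Phi(H).
\]
\end{proposition}

\begin{proof}
Let $m=\lceil\eps^{-2}\rceil$. Consider all windows of the form $(a2^\mu,(a+i)2^\mu]\cap\mathbb Z$ with integers $a$, $\mu\ge0$ and $1\le i\le2m$. For given $\mu$ and $i$, there are at most $8mD$ of them, where $D=X/(i2^\mu)\ge L^A$. By Proposition \ref{prop:tail}, all these windows satisfy
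\begin{equation}\label{links}
|S(I)|\le(1+C\eps)\Phi(|I|)
\end{equation}
outside an event of probability $O(m^2L^{1-\eps A})$, which is at most $L^{-2}$.

Given $H$ and $J$, choose $\mu$ with $m2^\mu\le H<2m2^\mu$. Then $J$ is the disjoint union of a possibly empty interval $J_0$ with endpoints in $2^\mu\mathbb Z$ and of dyadic intervals shorter than $2^\mu$, at most two of each length. The dyadic intervals of length at most $\sqrt H$ contribute at most $4\sqrt H=o(\Phi(H))$. All other non-empty pieces are windows to which \eqref{links} applies.

On $(0,X/L]$ the function $\Phi$ is increasing and satisfies $\Phi(t/2)\le\frac34\Phi(t)$. Thus $J_0$ contributes at most $(1+C\eps)\Phi(H)$. The remaining dyadic intervals together contribute $O(\Phi(2^\mu))$, and $\Phi(2^\mu)\le\Phi(H/m)\le2\eps\Phi(H)$.
\end{proof}

\subsubsection{The martingale part: lower bound}

We use the standard truncated second moment method, applied to exponential martingales.

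\begin{lemma}\label{lem:second}
Let $L^{5/\eps^2}\le N\le X$. For $1\le i\le N$, let $M_i=\sum_p\zeta_{p,i}$ be a finite sum of bounded real martingale differences with predictable bounds $|\zeta_{p,i}|\le\beta_{p,i}$. Let $G$ be the event that
\[
\max_{p,i}\beta_{p,i}\le L^{-10}\qquad\text{and}\qquad
\max_{i,j}\Big|\sum_p\E[\zeta_{p,i}\zeta_{p,j}\mid\cF_{p-1}]-\1_{\{i=j\}}\Big|\le L^{-10}.
\]
If $\PP(G^c)\le N^{-50}$, then
\[
\PP\Big(\max_iM_i<(1-3\eps)\sqrt{2\log N}\Big)=O(L^{-5}).
\]
\end{lemma}

\begin{proof}
For each $i$, replace $\zeta_{p,i}$ by $0$ from the first $p$ at which $\beta_{p,i}>L^{-10}$ or $\sum_{q\le p}\E[\zeta_{q,i}^2\mid\cF_{q-1}]>2$. This rule is predictable and changes nothing on $G$.

Let $a\in\mathbb R^N$ have at most two non-zero entries, each of modulus at most $3\sqrt L$. Put $\Psi(a)=\sum_p\log\E[e^{a\cdot\zeta_p}\mid\cF_{p-1}]\ge0$, so that $\E e^{a\cdot M-\Psi(a)}=1$. Since $|a\cdot\zeta_p|\le L^{-9}$, Taylor expansion gives
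\[
\Psi(a)=\big(\tfrac12+O(L^{-9})\big)\sum_p\E[(a\cdot\zeta_p)^2\mid\cF_{p-1}].
\]
On $G$ this equals $|a|^2/2+O(L^{-8})$. Hence
\begin{equation}\label{laplace}
\E[e^{a\cdot M}\1_G]\le(1+O(L^{-8}))\,e^{|a|^2/2}.
\end{equation}

Put $\lambda=(1-2\eps)\sqrt{2\log N}$ and $t=\eps\sqrt{2\log N}$, and let $e_i$ be the $i$-th unit vector. By the stopping rule, $\Psi(2\lambda e_i)\le5\lambda^2$ everywhere, so $\E e^{2\lambda M_i}\le N^{10}$. The Cauchy--Schwarz inequality then gives $\E[e^{\lambda M_i-\Psi(\lambda e_i)}\1_{G^c}]\le N^{-20}$. It follows that
\[
\E[e^{\lambda M_i-\lambda^2/2}\1_G]=1+O(L^{-8}).
\]
By \eqref{laplace} with $a=(\lambda\pm t)e_i$, the event $|M_i-\lambda|>t$ contributes at most $4e^{-t^2/2}=4N^{-\eps^2}$ to this expectation. Hence the variables
\[
Z_i=e^{\lambda M_i-\lambda^2/2}\,\1_{\{|M_i-\lambda|\le t\}}\,\1_G
\]
satisfy $\E Z_i=1+O(L^{-5})$. For $i\ne j$, \eqref{laplace} gives $\E Z_iZ_j\le1+O(L^{-8})$. Moreover, $Z_i\le e^{(\lambda+t)^2/2}\le N^{1-\eps}$, so $\E Z_i^2\le2N^{1-\eps}$. Therefore
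\[
\E\Big(\frac1N\sum_iZ_i-1\Big)^2=O(L^{-5}).
\]
With probability $1-O(L^{-5})$, some $Z_i$ is thus positive. In that case $G$ holds and $M_i\ge\lambda-t$.
\end{proof}

\begin{proposition}\label{prop:lower}
Let $u\in\U$, and let the integer $H$ satisfy \eqref{adm}. With probability $1-O(L^{-5})$, there is an integer $x\in[(1+\eps/2)X,(1+\eps)X]$ such that
\[
\Re(uS(x,H))\ge(1-O(\eps))\Phi(H).
\]
\end{proposition}

\begin{proof}
Consider the windows $(x,x+H]\cap\mathbb Z$, where $x$ runs over the multiples of $H$ in the given range. There are at least $\eps D/2-1$ of them. The density of $\cN$ in their union is $\varrho+o(1)$. By \eqref{sieve}, all but $o(D)$ of them therefore contain at least $(\varrho-\eps^2)H$ elements of $\cN$. By the choice of $\delta$, at most $\eps^2D$ of them contain more than $\eps^2H$ integers that are $X^\delta$-smooth.

We discard both exceptional kinds and keep at least $\eps D/4$ windows. Put $Y=X^\delta$ if $H\le X^\eta$, and $Y=y$ otherwise. Each remaining window satisfies $N_Y(I)\ge(\varrho-2\eps^2)H$. Next, we join strongly dependent windows by an edge.

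\emph{Narrow windows.} Join $I$ and $I'$ if at least $m_0$ primes $p>Y$ divide both an element of $I$ and an element of $I'$. At most $m_0H$ primes $p>Y$ divide an element of $I$. If $I'=(x',x'+H]$ is joined to $I$, then $x'$ lies in one of $H$ residue classes modulo each of $m_0$ such primes. The product of these primes exceeds $X^2$, so the residues determine $x'$. The degree of $I$ is thus at most $(m_0H^2)^{m_0}\le X^\eps\le D^{2\eps}$. If $I\neq I'$ are not joined, then $|\langle I,I'\rangle_Y|\le m_0$, by the bound on the increments in \eqref{private}.

\emph{Wide windows.} Join $I$ and $I'$ if $\max\{n,n'\}/\gcd(n,n')<\Lambda$ for some $n\in I$ and $n'\in I'$. Then $I'$ meets $(s/r)I$ for some positive integers $r,s<\Lambda$ with $s/r\le4$. The degree of $I$ is thus at most $6\Lambda^2\le6D^{2\eps}$. If $I\ne I'$ are not joined, then \eqref{bracket} and Lemma \ref{lem:quad} give $|\langle I,I'\rangle_Y|\le HL^{-20}$, outside an event of probability at most $D^{-100}$.

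In both cases, a greedy choice yields pairwise unjoined windows $I_1,\dots,I_N$ with $D^{1-3\eps}\le N\le D$. We apply Lemma \ref{lem:second} to
\[
M_i=\frac{\Re(uM_Y(I_i))}{\sqrt{\nu N_Y(I_i)}} .
\]
We have $N\ge L^{A/2}\ge L^{5/\eps^2}$. For narrow windows, $G$ always holds, by \eqref{private} and the covariance bound above. For wide windows, Lemma \ref{lem:char} and the covariance bound give $\PP(G^c)\le2N^2D^{-100}\le N^{-50}$. So, with probability $1-O(L^{-5})$, some $i$ satisfies
\[
\Re(uM_Y(I_i))\ge(1-3\eps)\sqrt{2\nu(\varrho-2\eps^2)H\log N}\ge(1-O(\eps))\Phi(H).
\]

Finally, $|R_Y(I_i)|=O(\eps)\Phi(H)$ for all $i$, outside an event of probability at most $2D^{-9}$. For wide windows this follows from Proposition \ref{prop:wide}. For narrow windows it follows from Proposition \ref{prop:narrow}, because $R_Y(I_i)$ has at most $\eps^2H$ terms.
\end{proof}

\subsubsection{Conclusion of the proof}

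Let $X$ run through the values $X_i=(1+\eps/2)^i$. At each of these scales, choose a set of $O(L/\eps^2)$ integers $H_0$ satisfying \eqref{adm}, such that every real $H\in[\exp(\ell^{10}),X/L^A]$ lies in one of the intervals $[H_0,(1+\eps^2)H_0]$.

We apply Proposition \ref{prop:chain}, and we apply Proposition \ref{prop:lower} to every $H_0$. The total probability of failure at scale $X_i$ is at most $2(\log X_i)^{-2}$, which is summable in $i$. By the Borel--Cantelli lemma, almost surely all the conclusions hold for all large $i$.

Now let $X=X_i\le X'<X_{i+1}$, and let $H$ satisfy \eqref{range} with $X'$ and $A+1$ in place of $X$ and $A$. Then $\exp(\ell^{10})\le H\le X/L^A$ and $\log(X'/H)\sim\log(X/H)$.

An interval $(x,x+H']$ with $X'\le x\le2X'$ and $H'\le H$ lies in $[X,4X]$ and contains at most $H+1$ integers. Hence Proposition \ref{prop:chain} gives \eqref{upper} at $X'$, with the factor $1+O(\eps)$.

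For the lower bound, take $H_0$ with $H_0\le H\le(1+\eps^2)H_0$. The point $x$ supplied by Proposition \ref{prop:lower} lies in $[X',(1+\eps)X']$. By Proposition \ref{prop:chain},
\[
|S(x,H)-S(x,H_0)|\le O(\Phi(\eps^2H))=O(\eps)\Phi(H).
\]
Since $\Phi(H_0)\ge(1-\eps)\Phi(H)$, this gives \eqref{lower} at $X'$, with the factor $1-O(\eps)$. \qed

\subsection{Proof of Corollaries \ref{cor1} and \ref{cor2}}

In Corollary \ref{cor1}, the condition \eqref{range} eventually holds for every $A$. It therefore suffices to apply Theorem \ref{thm} along a sequence $\eps\to0$.

In Corollary \ref{cor2}, the upper bound is \eqref{upper} with $X=x$. For the lower bound, let $X$ be large and $H=H(X)$. By \eqref{lower}, there is an $x\in[X,(1+\eps)X]$ with $\Re(uS(x,H))\ge(1-2\eps)\Phi(H)$. The two monotonicity assumptions give $H\le H(x)\le(1+\eps)H$. For small $\eps$ we have $x+H\le2X$, so \eqref{upper}, applied with the length $\eps H$, yields
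\[
|S(x,H(x))-S(x,H)|\le2\Phi(\eps H)=O(\sqrt\eps)\Phi(H).
\]
Since $\log(x/H(x))\sim\log(X/H)$, the claim follows by letting $\eps\to0$. \qed

\section{Appendix: Martingale, moment and divisor inequalities}

\begin{lemma}[Freedman \cite{Fr}, Theorem 1.6]\label{lem:freedman}
Let $(\zeta_j,\mathcal G_j)$ be a finite sequence of real martingale differences with $|\zeta_j|\le\beta_j$, where $\beta_j$ is $\mathcal G_{j-1}$-measurable. For $s,v,a>0$,
\[
\PP\Big(\sum_j\zeta_j\ge s,\ \sum_j\E[\zeta_j^2\mid\mathcal G_{j-1}]\le v,\ \max_j\beta_j\le a\Big)
\le\exp\Big(-\frac{s^2}{2(v+as)}\Big).
\]
\end{lemma}

This form follows by applying the cited theorem to $a^{-1}\zeta_j\1_{\{\beta_j\le a\}}$.

The next lemma is a version of Bonami's inequality \cite{Bo} for rational frequencies.

\begin{lemma}\label{lem:hyper}
Let $k\ge1$ be an integer and $b=\lceil\log_2k\rceil+7$. For any finite sum over coprime $r,s\in\cN$ with complex coefficients,
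\[
\Big\|\sum_{r,s}w(r,s)f(r)\overline{f(s)}\Big\|_{2k}^2\le\sum_{r,s}(\tau(r)\tau(s))^b|w(r,s)|^2 .
\]
\end{lemma}

\begin{proof}
Let $\chi$ be a random sign. Bonami's two-point inequality states that $\|x+\chi z\|_{2k}^2\le|x|^2+(2k-1)|z|^2$ for real $x,z$. It extends to complex $x,z$, because for given moduli the left-hand side increases with $|\Re(x\bar z)|$.

Let $Z=\sum_{j\ne0}w_jf(p)^j$, where $|j|=1$ in the Rademacher model. Then $\E Z=0$ and
\[
|Z|^2\le\Big(\sum_{j\neq0}|w_j|\Big)^2\le4\sum_{j\ne0}j^2|w_j|^2 .
\]
Let $Z'$ be an independent copy of $Z$. By Jensen's inequality, the symmetry of $Z-Z'$ and the two-point inequality,
\[
\|w_0+Z\|_{2k}^2\le\|w_0+\chi(Z-Z')\|_{2k}^2\le|w_0|^2+32k\sum_{j\ne0}j^2|w_j|^2\le\sum_j(|j|+1)^b|w_j|^2 .
\]
If the $w_j$ are polynomials in the values of $f$ and $\bar f$ at other primes, we apply this conditionally. Minkowski's inequality in $L^k$ then gives
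\[
\Big\|\sum_jw_jf(p)^j\Big\|_{2k}^2\le\sum_j(|j|+1)^b\|w_j\|_{2k}^2 .
\]
Induction on the number of primes proves the lemma, since $\prod_p(|j_p|+1)=\tau(r)\tau(s)$ when $r/s=\prod_pp^{j_p}$.
\end{proof}

The last lemma uses the factorisation argument of Landreau \cite{La}. We include the proof because we need uniformity in $k$.

\begin{lemma}\label{lem:div}
For $\eta\in(0,1/10)$ there is a constant $B=B(\eta)\ge1$ with the following property. Let $X$ be large in terms of $\eta$, and let $I\subset[X,4X]$ consist of $H$ consecutive integers, where $X^\eta\le H\le X/e$. Then, for all $k\ge1$ and $b=\lceil\log_2k\rceil+7$,
\[
\sum_{n\in I}\tau(n)^{4b+2}\le HL^{(2k)^B}.
\]
\end{lemma}

\begin{proof}
Let $n\in I$. Keep each prime factor larger than $\sqrt H$ as a separate factor. Multiply the other prime factors together one at a time, starting a new factor whenever the product exceeds $\sqrt H$. This writes $n$ as a product of at most $t=\lceil3/\eta\rceil$ factors, each of which is prime or at most $H$.

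Since $\tau$ is submultiplicative, we have $\tau(n)\le(2\tau(d))^t$ for some divisor $d\le H$ of $n$. Put $m=(4b+2)t$. The function $\tau^m$ is bounded by the $2^m$-fold divisor function, so
\[
\sum_{n\in I}\tau(n)^{4b+2}\le2^{m+1}H\sum_{d\le H}\frac{\tau(d)^m}d
\le2^{m+1}H(1+\log H)^{2^m}\le HL^{2^{m+1}}.
\]
As $4b+2\le4\log_2k+34$, we have $2^{m+1}\le(2k)^{35t}$. We may take $B=35t$.
\end{proof}

\end{document}
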